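\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\sech}{sech}
\begin{document}
\title[Soliton resolution beyond $L^2$]{Soliton resolution for the KdV equation beyond $L^{2}$. The sharp rate of decay.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{34B20, 35Q53, 37K15, 37K40}
\keywords{KdV equation, soliton resolution, slowly decaying potentials, embedded eigenvalues}

\begin{abstract}
We determine how fast smooth initial data must decay to guarantee that the solution of the Korteweg-de Vries (KdV) equation splits into solitons and a uniformly vanishing remainder. Decay $o(|x|^{-1/2})$ of the data and their derivative is sufficient, whatever the positive spectrum of the Schr\"odinger operator. Decay $\varepsilon|x|^{-1/2}$ is not sufficient for any $\varepsilon>0$. If the decay is slower by an arbitrarily slowly growing factor, a single solution can come back close to every potential without negative spectrum. Nevertheless, for data in $L^p$ with $p$ slightly above $2$, resolution always holds outside a set of times of density zero. It also holds almost surely, with no exceptional times, for random data in a range where the absolutely continuous spectrum is empty. The proofs replace scattering data by short-range approximations that depend on the energy.
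\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the behavior as $t\to+\infty$ of the solution to
\begin{equation}
\partial_tu-6u\partial_xu+\partial_x^3u=0,\qquad u(x,0)=q(x),\qquad x\in\R,\label{KdV}
\end{equation}
when the real profile $q$ tends to zero slowly. For rapidly decaying $q$ the answer comes from the \emph{inverse scattering transform} (IST) \cite{GGKM}. Each negative eigenvalue $-\kappa^2$ of $\LL_q=-\partial_x^2+q$ produces a soliton with speed $4\kappa^2$ and shape
\[
S_\kappa(x)=-2\kappa^2\sech^2\kappa x,
\]
and the rest of the solution dies out. This is called \emph{soliton resolution}; see Eckhaus-Schuur \cite{ES}, Deift-Venakides-Zhou \cite{DVZ} and Grunert-Teschl \cite{GT}. The classical proofs require at least that $q$ be short-range, $(1+|x|)q\in L^1$.

With slower decay $\LL_q$ may have infinitely many negative eigenvalues, as well as singular spectrum in $(0,\infty)$. Matveev asked for the long-time behavior with data like $cx^{-1}\sin 2x$ \cite{DGKM}. He also asked whether there is a bounded analog of the positon, the singular left-moving solution attached to a positive energy \cite{Mat}. Our starting point is Rybkin's paper \cite{Ryb19}, where (\ref{KdV}) is solved in closed form for one Wigner-von Neumann profile with a positive bound state, and the second question is left open. Later Grudsky-Rybkin \cite{GR22} extended the IST to weak Wigner-von Neumann potentials. Rybkin constructed bounded solutions carrying embedded eigenvalues \cite{Ryb21} and studied the resonant ray for an explicit family of data \cite{Ryb25}. The recent preprint \cite{IST} develops an IST for $L^2$ data and applies it in the region $x\ge ct$, $c>0$.

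Scattering theory for general potentials ends at $L^2$. For $q\in L^2$ the absolutely continuous spectrum still fills $[0,\infty)$ \cite{DK}. For random potentials of size $|x|^{-\alpha}$, $\alpha<1/2$, it is replaced by a dense set of positive bound states \cite{KU}, \cite{KLS}. The KdV solution continues to exist for smooth data of this kind (see \cite{KKZ}, \cite{Wang} for far more general results). However, we know of no description of its long-time behavior, and of no decaying profile for which soliton resolution has been shown to fail.

We find the rate of decay at which it fails. Let $\W^p$ be the space of real smooth functions whose derivatives of all orders $j\geq0$ belong to $L^p(\R)$. The precise statements are in Section \ref{main}. They say that, for an absolute constant $p_0>2$, the following holds.
\begin{itemize}
\item If $q$ has bounded derivatives and $q,q'=o(|x|^{-1/2})$, the solution resolves into solitons uniformly on the whole line. There is one soliton for each negative eigenvalue, and the positive spectrum contributes nothing.
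\item This is false if $o(|x|^{-1/2})$ is replaced by $\varepsilon|x|^{-1/2}$. For any $\omega(x)\to\infty$ there is even a $q=O(\omega(x)|x|^{-1/2})$ such that the limit points of $u(\cdot,t)$ are \emph{all} continuous $P$ with $\LL_P\ge0$.
\item For every $q\in\W^{p_0}$ resolution holds outside a set of times of density zero. This is false in $\W^p$ for $p>4$.
\item For random data of size $|x|^{-\alpha}$, $\alpha>1/p_0$, resolution holds almost surely with no exceptional times.
\end{itemize}

The main step is Theorem \ref{approx}. Near an energy $E>0$, the Green function of $\LL_{u(\cdot,t)}$ at a point $x$ feels only a piece of $q$, of length much less than $t$, around $x+12Et$. That piece has a reflection coefficient even if $q$ does not. It follows that $u(x,t)$ can differ noticeably from its soliton part only if these local reflection coefficients are large along the line $y=x+12Et$ in the $(y,E)$ plane. Decay or randomness excludes this, and a count of lines shows that it is always rare.

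Several ideas are borrowed. We recover $u$ from the argument of the Green function as in Gesztesy-Simon \cite{GS}. That limit profiles should be reflectionless, and that real transfer matrices preserve the modulus of the reflection coefficient, are ideas from Remling \cite{Rem11}, \cite{Rem15}, whose theorems concern the absolutely continuous spectrum. Data of infinite mass are split in the spirit of Vargas-Vega \cite{VV}. The counterexamples use refocusing of dispersed waves, as in Bona-Saut \cite{BSa}, and the asymptotics of Deift-Zhou \cite{DZ}.

Our $p_0$ is very close to $2$, and we do not know the best exponent. We assume smoothness throughout and do not describe the fine structure of the remainder.

\section{Analytic tools}

\subsection{Weyl solutions}\label{weyl}

Let $V$ be real and bounded, and let $\lambda=k^2\in\mathbb{C}^+$ with $\im k>0$. Denote by $\psi_\pm$ the solutions of $\LL_V\psi=\lambda\psi$ that are square integrable at $\pm\infty$, and put
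\[
m_\pm=\pm\psi_\pm'/\psi_\pm,\qquad G=-1/(m_++m_-).
\]
These are Herglotz functions of $\lambda$, and $G(x;\lambda)$ is the diagonal of the resolvent kernel. For $V=0$ it equals $G_0=i/(2k)$. For $\lambda=iY$ with $Y\ge4\|V\|_\infty$ the resolvent series gives
\begin{equation}
\frac{G}{G_0}=1-\frac{i}{2k}\int e^{2ik|s|}V(x+s)\,ds+O\big(\|V\|_\infty^2Y^{-2}\big).\label{Born}
\end{equation}
An exponent written as $O(1)$ is always bounded by an absolute constant.

\begin{lemma}\label{apriori}
Let $B\ge2$ be an upper bound for $|V|$, $|\lambda|$ and $1/\im\lambda$. Then $|m_\pm|$, $1/\im m_\pm$, and the $L^2$ and $L^\infty$ norms of $\psi_\pm(x\pm\cdot)/\psi_\pm(x)$ on $(0,\infty)$ are at most $B^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\psi_+(x)=1$ and $N=\|\psi_+\|_{L^2(x,\infty)}$, so that $\im m_+=N^2\im\lambda$. Since $|\psi_+''|\le2B|\psi_+|$, the Sobolev inequality gives $|\psi_+|+|\psi_+'|\le CBN$ on $[x,\infty)$. Hence $1\le CBN$ and $N^2/B\le CBN$, and the claims follow. The other sign is symmetric.
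\end{proof}

If $V_i\to V$ weak-$*$ in $L^\infty$, solutions with convergent Cauchy data converge in $C^1_{\rm loc}$. By the lemma, limits of Weyl solutions are Weyl solutions. Therefore the Green functions converge locally uniformly on $\R\times\mathbb{C}^+$.

\subsection{Short-range scattering}

For $V\in C_c^\infty$ the functions $m_\pm$ continue analytically across $(0,\infty)$, where $\im m_\pm>0$. The reflection coefficient satisfies
\begin{equation}
|R(k)|=\left|\frac{\overline{m_+}+m_-}{m_++m_-}\right|,\qquad\lambda=k^2>0.\label{Rm}
\end{equation}
For a Schwartz potential with eigenvalues $-\kappa_n^2$ the Zakharov-Faddeev identities \cite{ZF} read
\begin{equation}
\begin{aligned}
\int V^2&=\frac{16}{3}\sum\kappa_n^3-\frac8\pi\int_0^\infty k^2\log(1-|R|^2)\,dk,\\
\int(V'^2+2V^3)&=-\frac{64}{5}\sum\kappa_n^5-\frac{32}\pi\int_0^\infty k^4\log(1-|R|^2)\,dk.
\end{aligned}\label{ZF}
\end{equation}
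Since $\kappa_n^2\le\|V\|_\infty$, they imply
\begin{equation}
\int_0^\infty|R(\sqrt E)|^2E^{j+1/2}\,dE\le C(1+\|V\|_\infty)\|V\|_{H^j}^2,\qquad j=0,1.\label{Planch}
\end{equation}
Here and below $H^j$ is the Sobolev space.

\subsection{Miura potentials and Hankel operators}

This subsection is needed only for the counterexamples. Let $\M$ be the set of potentials $V=\nu'+\nu^2$ with $\nu$ real and Schwartz. For them $\LL_V=(\partial_x+\nu)(-\partial_x+\nu)\ge0$. The substitution
\[
\psi=Ae^{ikx}+Be^{-ikx},\qquad\psi'-\nu\psi=ik(Ae^{ikx}-Be^{-ikx})
\]
turns $\LL_V\psi=k^2\psi$ into
\begin{equation}
A'=\nu e^{-2ikx}B,\qquad B'=\nu e^{2ikx}A.\label{ZS}
\end{equation}
For real $k$, the transfer matrix of (\ref{ZS}) from $-\infty$ to $+\infty$ and the right reflection coefficient of $V$ are
\[
\mathbb{M}_\nu=\begin{pmatrix}\bar a&b\\ \bar b&a\end{pmatrix},\qquad|a|^2-|b|^2=1,\qquad R=b/a.
\]
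We use the following standard facts \cite{BC}, \cite{DZ}. The map $\nu\mapsto R$ is a bijection onto the Schwartz functions with $R(-k)=\overline{R(k)}$ and $\|R\|_\infty<1$. If $\nu$ evolves by the mKdV equation $\nu_t-6\nu^2\nu_x+\nu_{xxx}=0$, then $V$ evolves by KdV, $a$ is constant, and $b$ is multiplied by $e^{8ik^3t}$. The conservation laws bound each $\|\nu(\cdot,t)\|_{H^j}$ for all $t$ in terms of its initial value.

Put $F(s)=\frac1{2\pi}\int R(k)e^{iks}dk$ and $F_x=F(2x+\cdot)$. The Hankel operator $\mathbb{H}_x$ on $L^2(0,\infty)$ with kernel $F(2x+s+s')$ has norm at most $\|R\|_\infty$. The Marchenko equation \cite{Mar} gives
\begin{equation}
\frac12\int_x^\infty V=-F(2x)+\big\langle(I+\mathbb{H}_x)^{-1}F_x,F_x\big\rangle_{L^2(0,\infty)}.\label{GLM}
\end{equation}
Let $\M_0$ consist of those $V\in\M$ for which $R\in C_c^\infty(\R\setminus\{0\})$. For continuous $P$, the inequality $\LL_P\geq0$ is understood on $C_c^\infty(\R)$.

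\begin{lemma}\label{cont}
\begin{enumerate}
\item Let $V_i,V\in\M$ with $\sup_i\|V_i\|_{H^1}<\infty$ and $\sup_i\|R_i\|_\infty<1$. If $F_i\to F$ in $L^2(s_0,\infty)$ for every $s_0$, then $V_i\to V$ locally uniformly.
\item Every continuous $P$ with $\LL_P\ge0$ is a locally uniform limit of elements of $\M_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\|(\mathbb{H}_{x,i}-\mathbb{H}_x)f\|_2\le\|F_i-F\|_{L^2(2x,\infty)}\|f\|_1$. So the Hankel operators converge strongly, and so do the inverses in (\ref{GLM}). The right side of (\ref{GLM}) therefore converges in $L^2_{\rm loc}$. Thus $V_i\to V$ as distributions, and the $H^1$ bound makes the convergence locally uniform.

(2) Fix a compact interval $J$ and a smooth $P_1>P$ close to $P$ on $J$. By Sturm's theory $\psi''=P_1\psi$ has a solution that is positive near $J$. Cutting off $\nu=\psi'/\psi$, we get $V\in\M$ equal to $P_1$ on $J$. Multiply its reflection coefficient by even functions in $C_c^\infty(\R\setminus\{0\})$ increasing from $0$ to $1$, and apply (1). The $H^1$ bound follows from (\ref{ZF}).
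\end{proof}

\begin{lemma}\label{back}
Let $\nu(x,t)$ be a Schwartz solution of mKdV whose reflection coefficient is supported in $0<k_1<|k|<k_2$, and put $\beta=-\frac1{2\pi}\log(1-|R|^2)$. Fix $\chi\in C_c^\infty(0,\infty)$, $0\le\chi\le1$, equal to $1$ on $[12k_1^2,12k_2^2]$, and let
\[
g_t(x)=\chi(x/t)\,\nu(x,-t).
\]
Then, as $t\to+\infty$, $\nu(\cdot,-t)-g_t=O(t^{-N})$ in $L^1$ and in $H^j$ for all $N,j$, and
\begin{equation}
\limsup_{t\to\infty}\sqrt t\,\|g_t^{(j)}\|_\infty\le C(j,k_1,k_2)\|\beta\|_\infty^{1/2}.\label{gt}
\end{equation}
\end{lemma}

\begin{proof}
Replacing $\nu$ by $-\nu$ changes the sign of $R$. Subtracting the two versions of (\ref{GLM}), we get
\[
|\nu(x)|\le2|F(2x)|+2(1-\|R\|_\infty)^{-1}\|F_x\|^2.
\]
At time $-t$ the phase in $F(s)$ is $ks-8k^3t$. Integration by parts gives $\nu(x,-t)=O((t+|x|)^{-N})$ for $x\ge12k_2^2t$. The function $\tilde\nu(x,t)=\nu(-x,-t)$ also solves mKdV, and $|\tilde R|=|R|$. The same argument for $\tilde\nu$ gives this bound for $x\le12k_1^2t$. Interpolation with the uniform Sobolev bounds proves the first claim.

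The theorem of Deift-Zhou \cite{DZ}, applied to $\tilde\nu$, states that
\[
\nu(x,-t)=\Big(\frac{\beta(k)}{3tk}\Big)^{1/2}\cos\big(16tk^3-\beta(k)\log(192tk^3)+\phi(k)\big)+O(t^{-3/4})
\]
uniformly for $k=\sqrt{x/12t}$ in compact subsets of $(0,\infty)$, where
\[
\phi(k)=\mathrm{const}+\arg\Gamma(i\beta(k))-\arg\tilde R(k)-2\int_{-k}^k\log|s-k|\,d\beta(s).
\]
The functions $\sqrt\beta\,e^{i\arg\tilde R}$ and $\arg\Gamma(i\beta)=\arg\Gamma(1+i\beta)-\pi/2$ are smooth, and $\partial_x(16tk^3)=2k$. So the leading term obeys (\ref{gt}). The remainder times $\chi(x/t)$ is $O(t^{-3/4})$ and has bounded derivatives of all orders. By interpolation each of these derivatives is $o(t^{-1/2})$.
\end{proof}

\subsection{A lemma on analytic functions}

The next statement carries a bound for the argument across a thin strip in which the function is known only crudely. We write $\Arg$ for the principal argument.

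\begin{lemma}\label{strip}
Let $\epsilon>0$ be small and $N\ge1/\epsilon$. Let $g$ be analytic near the half-disc $\{|z|\le20,\ \im z\ge0\}$, with $\re g>0$ on $[-20,20]$. Suppose that $\log|g|\le e^{1/\epsilon}$ on the half-disc, and that $1/N\le|g|\le N$ on its part $\im z\ge\epsilon$. Then
\[
\int_{-1}^1|\Arg g(s+i\epsilon)|\,ds\le\int_{-20}^{20}|\Arg g(s)|\,ds+C\epsilon\log^2N.
\]
\end{lemma}

\begin{proof}
Put
\[
\Omega(z)=\frac1\pi\int_{-20}^{20}\frac{\Arg g(s)}{s-z}\,ds,\qquad H=ge^{-\Omega}.
\]
On the half-disc $|\Omega(z)|\le\log(60/\im z)$. The function $H$ is positive on $(-20,20)$ and extends by reflection to $|z|<20$. Where $|\im z|\ge\epsilon$ we have $\log|H|\le3\log N$. The sub-mean value inequality on unit discs gives $\log|H|\le2e^{1/\epsilon}$ for $|z|<19$. Hence on the rectangle $|\re z|\le18$, $|\im z|\le\epsilon$ the maximum principle gives
\[
\log|H(z)|\le3\log N+4e^{1/\epsilon}\,\frac{\cosh(\re z/\epsilon)\cos(\im z/\epsilon)}{\cosh(18/\epsilon)}.
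\]
Thus $\log|H|\le4\log N$ for $|z|\le16$, while $\log|H(i)|\ge-2\log N$. By Jensen's formula and Landau's lemma \cite[\S3.9]{Tit},
\[
H'(z)/H(z)=\sum_j(z-z_j)^{-1}+O(\log N),\qquad|z-i|\le3,
\]
where the sum has $O(\log N)$ terms. Integrating upward from the real axis, we get
\[
\int_{-1}^1|\Arg H(s+i\epsilon)|\,ds\le\iint_{[-1,1]\times[0,\epsilon]}|H'/H|\le C\epsilon\log(1/\epsilon)\log N.
\]
Finally, $|\Arg g|\le|\Arg H|+|\im\Omega|$, and $\im\Omega$ is the Poisson integral of $\Arg g$ restricted to $[-20,20]$.
\end{proof}

\section{Slowly decaying data and their short-range approximation}

\subsection{The solution}

The spaces $\W^p$ increase with $p$, and their elements tend to zero at infinity. So $\LL_q$ has essential spectrum $[0,\infty)$ and simple negative eigenvalues $-\kappa_1^2<-\kappa_2^2<\cdots$. If there are exactly $N\geq0$ of them, we put $\kappa_{N+1}=0$.

\begin{lemma}\label{exist}
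For $q\in\W^4$ the problem (\ref{KdV}) has a unique solution $u\in C^1([0,\infty);\W^4)$. If $q=v_0+w_0$ with $w_0\in\W^2$ and $\|v_0\|_{W^{8,4}}\le T^{-2}$, $T\ge1$, then $u=v+w$, where for $0\le t\le2T$
\begin{equation}
\|v\|_{W^{4,4}}\le CT\|v_0\|_{W^{8,4}},\qquad\|w\|_{H^1}\le C(1+\|w_0\|_{H^1})^{5/3}.\label{vw}
\end{equation}
If $w_0$ and $t$ are fixed and $\|v_0\|_{W^{8,4}}\to0$, then $u(\cdot,t)$ converges uniformly to the solution with data $w_0$.
\end{lemma}

\begin{proof}
Take any splitting $q=v_0+w_0$ with $w_0\in\W^2$, and let $v=e^{-t\partial_x^3}v_0$. The function $e^{it\xi^3}(1+\xi^2)^{-2}$ has $H^1$ norm $O(1+t)$, so its Fourier transform has $L^1$ norm $O(1+t)$. Hence $v\in C^1([0,\infty);\W^4)$ and
\[
\epsilon(t):=\|v\|_{W^{4,4}}\le C(1+t)\|v_0\|_{W^{8,4}}.
\]
The equation for $w$ is
\[
w_t-6ww_x+w_{xxx}=f:=6(vw)_x+6vv_x,
\]
and $vv_x\in\W^2$. The classical energy method \cite{BSm} gives a solution in $\W^2$, which continues as long as $\|w\|_{H^2}$ stays bounded. Consider the KdV integrals
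\[
I_0=\int w^2,\quad I_1=\int(w_x^2+2w^3),\quad I_2=\int(w_{xx}^2+10ww_x^2+5w^4).
\]
Only $f$ contributes to their derivatives. With $\delta=\epsilon+\epsilon^2$, integration by parts gives
\begin{gather*}
|I_0'|\le C\delta(1+I_0),\qquad|I_1'|\le C\delta(1+\|w\|_{H^1}^2+\|w\|_3^3),\\
|I_2'|\le C(\|w\|_{H^1})\,\delta\,(1+\|w\|_{H^2}^2).
\end{gather*}
Also $\|w\|_3^3\le\frac14\|w_x\|_2^2+C\|w\|_2^{10/3}$. Gronwall's inequality, applied to $I_0$, $I_1$ and $I_2$ in turn, gives global existence. It gives (\ref{vw}) as well, because there $\delta\le C/T$.

By Duhamel's formula, any solution in $C^1([0,\infty);\W^4)$ differs from $e^{-t\partial_x^3}q$ by a continuous $\W^2$-valued function. So the $L^2$ energy estimate applies to the difference of two solutions and proves uniqueness. If $u^0$ is the solution with data $w_0$, the same estimate for $z=w-u^0$ reads
\[
\frac d{dt}\|z\|_2^2\le6\|u_x^0\|_\infty\|z\|_2^2+2\|f\|_2\|z\|_2.
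\]
As $v_0\to0$ we get $z\to0$ in $L^2$, and then in $L^\infty$ by (\ref{vw}).
\end{proof}

We now fix the scales. Let $T$ be a large power of $2$, and put
\begin{equation}
\begin{gathered}
K=T^\gamma,\qquad\Lambda=K^{17},\qquad h=K^{-100},\qquad\eta=K^{-120},\\
d=600hT,\qquad p_0=2+\gamma/8.
\end{gathered}\label{scales}
\end{equation}
The exponents of $K$ below do not depend on $\gamma$. We choose the absolute constant $\gamma>0$ so small that each of the finitely many powers of $K$ that occur is at most $T^{1/20}$.

For the rest of this section $q\in\W^{p_0}$. Constants $C$, and the meaning of ``large $T$'', may depend on $q$. Let $\chi_n$ be a smooth partition of unity by integer translates of one bump function, and let $a_n=\|\chi_nq\|_{C^8}$. Then $\sum a_n^{p_0}<\infty$. Take $w_0=\sum_{a_n>T^{-9}}\chi_nq$, so that $\|w_0\|_{H^1}^2\le CK^{9/8}$ and $\|v_0\|_{W^{8,4}}^4\le CT^{-9}$. By (\ref{vw}), for large $T$,
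\begin{equation}
u=v+w,\qquad\|v\|_{C^1}\le1/T,\qquad\|w\|_{H^1}\le K/2\qquad(0\le t\le2T).\label{split}
\end{equation}
In particular $|u|\le K$.

\subsection{Growth of the Weyl solutions}

The KdV equation is the compatibility condition of
\begin{equation}
-\psi_{xx}+u\psi=\lambda\psi,\qquad\psi_t=(2u+4\lambda)\psi_x-u_x\psi.\label{Lax}
\end{equation}
The Wronskian of two solutions of (\ref{Lax}) is independent of $x$ and $t$.

The Weyl solutions $\psi_\pm(x,t)$ can be normalized to solve (\ref{Lax}). To see this, let $g=(\LL_{u(\cdot,t)}-\lambda)^{-1}f$ with $f\in C_c^\infty$. On either half-line outside the support of $f$, the function $g_t-(2u+4\lambda)g_x+u_xg$ is square integrable and solves the first equation. For suitable $f$, and locally in $t$, $g$ is not zero there. So this function equals $c(t)g$, and a factor depending on $t$ removes $c$.

Fix $y$. Let $\theta,\varphi$ solve (\ref{Lax}) with $\theta=\varphi_x=1$ and $\theta_x=\varphi=0$ at $(y,0)$. They are entire in $\lambda$ and real for real $\lambda$. With $m_\pm=m_\pm(y,0;\lambda)$ we may take $\psi_\pm=\theta\pm m_\pm\varphi$, and then
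\begin{equation}
G(x,t;\lambda)=-\frac{(\theta+m_+\varphi)(\theta-m_-\varphi)}{m_++m_-}.\label{G}
\end{equation}
This is a quadratic form in $(\theta,\varphi)$ whose matrix is the Weyl matrix of $\LL_q$. So it is analytic off the spectrum of $\LL_q$. Exchanging the roles of $0$ and $t$, we see that the spectrum is conserved.

\begin{lemma}\label{growth}
Let $T$ be large, $0\le t\le2T$, $|\lambda|\le2\Lambda$ and $\ell=T+|x-y|$. If $\im\lambda\ge\eta$, then
\begin{equation}
\log\left|\frac{\psi_\pm(x,t)}{\psi_\pm(y,0)}\right|=\mp\im\big(k(x-y)+4k^3t\big)+O(\ell T^{-1/3}).\label{fine}
\end{equation}
For $t=0$ this remains true if $q$ is replaced by any $V$ with $|V|\le|q|$. With no restriction on $\im\lambda$,
\begin{equation}
|\theta(x,t)|+|\varphi(x,t)|\le\exp(K^{60}\ell).\label{crude}
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi=\log\psi_+-ikx-4ik^3t$. In this proof $m_+$ is taken at $(x,t)$. Since $\partial_x[(\psi_+'-ik\psi_+)e^{ikx}]=u\psi_+e^{ikx}$, we have
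\[
\Phi_x=m_+-ik=-\int_0^\infty u(x+s,t)e^{iks}\frac{\psi_+(x+s,t)}{\psi_+(x,t)}\,ds.
\]
By (\ref{Lax}), $\Phi_t=2um_++4\lambda\Phi_x-u_x$. If $J$ is an interval of length $T$, then $\int_J|u|\le K\sqrt T$ by (\ref{split}). Lemma \ref{apriori} and the bound $1/\im k\le K^{O(1)}$ now give
\[
\int_J|\Phi_x|\,dx+\Big|\int_J\Phi_t\,dx\Big|\le K^{O(1)}\sqrt T.
\]
So the oscillation of $\Phi$ on $J$ is at most $K^{O(1)}\sqrt T$, and the mean of $\Phi$ over $J$ changes by at most $K^{O(1)}\sqrt T$ during the time $2T$. Hence $|\Phi(x,t)-\Phi(y,0)|\le K^{O(1)}\ell T^{-1/2}$, which implies (\ref{fine}). For $t=0$ only the size of $q$ was used. The proof for $\psi_-$ is the same.

On the unit interval $J=[y,y+1]$, every solution of the first equation in (\ref{Lax}) obeys $\|\psi\|_{C^1(J)}\le C\Lambda\|\psi\|_{L^2(J)}$. Since $\int_J|u_x|\le K$, the second equation gives $\partial_t\|\psi\|_{L^2(J)}^2\le C\Lambda^3\|\psi\|_{L^2(J)}^2$. Gronwall's inequality, first in $t$ and then in $x$, gives (\ref{crude}).
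\end{proof}

From now on $T$ is determined by $T\le t<2T$. Let $\phi_n(\cdot,t)$ be a real normalized eigenfunction of $\LL_{u(\cdot,t)}$ for $-\kappa_n^2$.

\begin{corollary}\label{speed}
If $t_i\to\infty$ and $x_i/t_i\to c\in[-\infty,\infty]$ with $c\neq4\kappa_n^2$, then $\phi_n(x_i,t_i)\to0$.
\end{corollary}

\begin{proof}
Fix $y$ with $\phi_n(y,0)\ne0$. The functions $\psi_\pm=\theta\pm m_\pm\varphi$ are analytic on a fixed small disc centered at $-\kappa_n^2$, and they coincide at the center. Taking residues in (\ref{G}), we get
\[
|\phi_n(x,t)|=|\phi_n(y,0)|\,|\psi_\pm(x,t;-\kappa_n^2)|.
\]
Apply the sub-mean value inequality on a fixed circle in this disc to the subharmonic function $\log|\psi_\pm|\pm\im(k(x-y)+4k^3t)$. Where $|\im\lambda|\ge\eta$ it is $O(\ell T^{-1/3})$, by (\ref{fine}) and symmetry. On the remaining arcs, of length $O(\eta)$, it is at most $CK^{60}\ell$. Choosing the better sign, we find
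\[
\log|\phi_n(x,t)|\le-\kappa_n|x-4\kappa_n^2t|+o(t+|x|).\qedhere
\]
\end{proof}

\subsection{Short-range approximation at a given energy}

The Green function of a soliton is purely imaginary on $(0,\infty)$. We measure the deviation from this property by
\[
D(x,t)=\int_0^\Lambda\Big|\arg G(x,t;E+i\eta)-\frac\pi2\Big|\,dE.
\]
Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let $R_y$ be the reflection coefficient of the short-range potential
\[
q_y(s)=q(s)\,\chi\big((s-y)/d\big).
\]
A \emph{cell} is a pair $(y,E)$ with $y\in hT\Z$ and $E\in\mathcal{E}:=h\Z\cap[1/K,\Lambda]$. Its \emph{weight} is
\[
r(y,E)=\int_{I_E}|R_y(\sqrt\lambda)|\,d\lambda\le40h,\qquad I_E=[E-20h,E+20h].
\]

\begin{theorem}\label{approx}
Let $y(E)$ be a point of $hT\Z$ nearest to $x+12Et$. Then for all large $t$ and all $x$,
\begin{equation}
D(x,t)\le\frac\pi2\sum_{E\in\mathcal{E}}r(y(E),E)+\frac CK.\label{key}
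\end{equation}
\end{theorem}

\begin{proof}
Fix $E\in\mathcal{E}$ and $y=y(E)$. Let $\tilde\psi_\pm$ and $\tilde m_\pm$ correspond to $q_y$. Define $\tilde G$ by (\ref{G}), with $\tilde m_\pm(y)$ in place of $m_\pm$ but with \emph{the same} $\theta$ and $\varphi$. We study $\tilde G$ on the half-disc $|\lambda-E|\le20h$, $\im\lambda\ge0$.

\emph{Away from the real axis.} Let $\im\lambda\ge\eta$ and $b=\im k$. Then $b^2\le h$ and $bhT\ge T^{19/20}$. Since $|x-y|\le CT\Lambda$, the error in (\ref{fine}) is $O(T^{3/4})$. By the choice of $y$, the main term has modulus
\[
b\,|x-y+12t\re\lambda+8b^2t|\le500\,bhT.
\]
Now $\varphi=(\psi_+-\psi_-)/(m_++m_-)$ and $\theta=\psi_+-m_+\varphi$. So Lemma \ref{apriori} gives $|\theta|+|\varphi|\le e^{501bhT}$.

At time zero the Wronskian of $\psi_\pm$ and $\tilde\psi_\pm$ is constant on $[y-d,y+d]$. Hence
\[
(m_\pm-\tilde m_\pm)(y)=(m_\pm-\tilde m_\pm)(y\pm d)\,\frac{\psi_\pm(y\pm d)\,\tilde\psi_\pm(y\pm d)}{\psi_\pm(y)\,\tilde\psi_\pm(y)}.
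\]
By Lemmas \ref{apriori} and \ref{growth}, this is at most $e^{-1199bhT}$ in modulus. Inserting both estimates in (\ref{G}), and using Lemma \ref{apriori} for $G$, we get
\begin{equation}
|G-\tilde G|\le e^{-\sqrt T},\qquad|\tilde G|+1/|\tilde G|\le K^{O(1)}\qquad(\im\lambda\ge\eta).\label{close}
\end{equation}

\emph{On the whole half-disc.} Normalize $\tilde\psi_+(y+2d)=1$. The function $\im(\tilde\psi_+'\overline{\tilde\psi_+})$ is nonincreasing, so at $y$ it is at least $\re k\ge1/K$. By Gronwall's inequality $|\tilde\psi_+(y)|+|\tilde\psi_+'(y)|\le\exp T^{3/2}$. Thus $|\tilde m_+|$ and $1/\im\tilde m_+$ are at most $K\exp(2T^{3/2})$, and likewise for $\tilde m_-$. Together with (\ref{crude}) this shows that $\tilde G$ is analytic near the closed half-disc and that $\log|\tilde G|\le T^2$ on it.

\emph{On the real axis.} Here $\theta,\varphi$ are real and not both zero, so $\sigma=\theta+\tilde m_+\varphi\ne0$. Expressing $\theta-\tilde m_-\varphi$ through $\sigma$ and $\bar\sigma$, we find
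\[
-i\tilde G=\frac{|\sigma|^2}{2\im\tilde m_+}\left(1-\frac{\overline{\tilde m_+}+\tilde m_-}{\tilde m_++\tilde m_-}\cdot\frac\sigma{\bar\sigma}\right).
\]
By (\ref{Rm}), $\re(-i\tilde G)>0$ and $|\Arg(-i\tilde G)|\le\arcsin|R_y|\le\frac\pi2|R_y|$.

Apply Lemma \ref{strip} to $g(z)=-i\tilde G(E+hz)$, with $\epsilon=\eta/h=K^{-20}$ and $N=K^{O(1)}$. This is possible because $T^2\le e^{1/\epsilon}$ for large $T$. In view of (\ref{close}),
\[
\int_{E-h}^{E+h}\Big|\arg G(x,t;s+i\eta)-\frac\pi2\Big|\,ds\le\frac\pi2r(y,E)+C\eta\log^2K.
\]
These intervals cover $[1/K,\Lambda]$, and there are at most $\Lambda/h=K^{117}$ of them. Summation gives (\ref{key}).
\end{proof}

\subsection{From the Green function to solitons}

Let $\mathcal{T}\subset[0,\infty)$ be unbounded. We say that $u$ \emph{resolves into solitons along} $\mathcal{T}$ if there are functions $x_n(t)$, one for each negative eigenvalue, such that $x_n(t)/t\to4\kappa_n^2$ along $\mathcal{T}$ and
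\begin{equation}
\limsup_{t\to\infty,\ t\in\mathcal{T}}\ \sup_{x\in\R}\Big|u(x,t)-\sum_{n=1}^NS_{\kappa_n}(x-x_n(t))\Big|\le2\kappa_{N+1}^2\label{res}
\end{equation}
for every finite $N\ge0$ not exceeding the number of negative eigenvalues. If that number is finite, the remainder after subtracting all solitons tends to zero uniformly. If it is infinite, the same is true with $N=N(t)$ growing slowly enough.

\begin{theorem}\label{criterion}
If $\sup_xD(x,t)\to0$ along $\mathcal{T}$, then $u$ resolves into solitons along $\mathcal{T}$.
\end{theorem}

\begin{proof}
\emph{Step 1: a trace formula.} Let
\[
\Sigma(x,t)=\{E<0:G(x,t;E)<0\}\subset[-\kappa_1^2,0].
\]
We claim that, as $t\to\infty$ and uniformly in $x$,
\begin{equation}
u(x,t)=-2|\Sigma(x,t)|+O(D(x,t))+o(1).\label{trace}
\end{equation}
The function $\zeta=\arg G-\arg G_0$ is bounded and harmonic in $\mathbb{C}^+$. By (\ref{split}), $|u(x+s,t)-u(x,t)|\le K|s|^{1/2}$. So (\ref{Born}) with $Y=K^8$ gives $G/G_0=1+u/(2iY)+O(KY^{-5/4})$, whence $u=-2Y\zeta(iY)+O(1/K)$. By the Poisson formula in $\im\lambda>\eta$,
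\[
u=-\frac2\pi\int W(E)\,\zeta(E+i\eta)\,dE+O(1/K),\qquad W(E)=\frac{Y(Y-\eta)}{E^2+(Y-\eta)^2}.
\]
Here $0<W\le2$, and $W\to1$ locally uniformly. The part $|E|>\Lambda$ of the integral is $O(Y^2/\Lambda)=O(1/K)$. For $E>0$ we have $\zeta=\arg G-\pi/2+O(\min(1,\eta/E))$, so the part $0<E<\Lambda$ is $O(D+\eta\log K)$. On the negative axis the boundary values of $\zeta$ are $\pi1_\Sigma$. So for $E<0$, $\zeta(E+i\eta)$ is the Poisson integral of $\pi1_\Sigma$ up to $O(\min(1,\eta/|E|))$, and the part $-\Lambda<E<0$ is $\pi|\Sigma|+o(1)$. This proves (\ref{trace}).

\emph{Step 2: limit profiles.} Let $t_i\to\infty$ in $\mathcal{T}$, let $x_i$ be arbitrary, and put $u_i=u(x_i+\cdot,t_i)$. By (\ref{trace}) the $u_i$ are uniformly bounded. Pass to a subsequence such that $u_i\to P$ weak-$*$ and $x_i/t_i$ converges in $[-\infty,\infty]$. By Subsection \ref{weyl}, the Green functions $G_i(s;\lambda)$ converge to $G_P(s;\lambda)$ in $\mathbb{C}^+$. They are Herglotz functions analytic off the spectrum of $\LL_q$, so the convergence holds off that spectrum, locally uniformly in $(s,\lambda)$. In particular the residues converge. By Corollary \ref{speed}, $\LL_P$ has at most one negative eigenvalue. If there is one, it is some $-\kappa_n^2=:-\kappa^2$, and its normalized eigenfunction $\phi$ satisfies
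\begin{equation}
\phi_n(x_i+s,t_i)^2\to\phi(s)^2\quad\text{locally uniformly.}\label{mass}
\end{equation}
If there is none, put $\phi=0$ and $\kappa=1$.

Fix $s$. The bounded harmonic functions $\arg G_i(s;\cdot+i\eta_i)$ converge pointwise to $\arg G_P(s;\cdot)$, so their boundary values converge weak-$*$. Since $D\to0$, we get $\arg G_P=\pi/2$ almost everywhere on $(0,\infty)$. On $(-\infty,0)$ the function $G_P$ is positive below the spectrum and increasing away from its possible pole. So it is negative on an interval $(-\kappa^2,-\kappa^2+a(s))$, which may be empty. These boundary values and (\ref{Born}) determine $\log(G_P/G_0)$:
\[
G_P(s;\lambda)=\frac i{2k}\Big(1-\frac{a(s)}{\lambda+\kappa^2}\Big).
\]
The residue at $-\kappa^2$ gives $a=2\kappa\phi^2$.

If $s_i\to s$, then $|\Sigma(x_i+s_i,t_i)|\to a(s)$ by dominated convergence. So by (\ref{trace}), $u_i\to P=-4\kappa\phi^2$ locally uniformly. The eigenvalue equation becomes $\phi''=\kappa^2\phi-4\kappa\phi^3$. Its only nonzero decaying solutions are $\pm\sqrt{\kappa/2}\,\sech\kappa(s-s_0)$. Thus either $P=0$, or $P$ is a translate of some $S_{\kappa_n}$ and (\ref{mass}) holds.

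\emph{Step 3: the centers.} Let $x_n(t)$ be a point of maximum of $\phi_n(\cdot,t)^2$, and apply Step 2 with $x_i=x_n(t_i)$. The functions $\phi_n(x_i+\cdot,t_i)/\phi_n(x_i,t_i)$ have Cauchy data $(1,0)$ at zero and are bounded by $1$. Their limit is a bounded solution of $\LL_P\psi=-\kappa_n^2\psi$ with a maximum at zero. As $P$ is zero or a soliton, this forces $P=S_{\kappa_n}$. Therefore $u(x_n(t)+\cdot,t)\to S_{\kappa_n}$ locally uniformly along $\mathcal{T}$. By (\ref{mass}), all the mass of $\phi_n^2$ concentrates at bounded distance from $x_n(t)$. By Corollary \ref{speed}, $x_n(t)/t\to4\kappa_n^2$.

Finally, let $(x_i,t_i)$ realize the upper limit in (\ref{res}). If $x_i-x_n(t_i)$ has a bounded subsequence for some $n\le N$, that limit is zero. Otherwise it is $|P(0)|$ for a profile $P$ from Step 2. By (\ref{mass}), $P$ is not a translate of $S_{\kappa_n}$ with $n\le N$, since the mass of $\phi_n^2$ is elsewhere. Hence $|P(0)|\le2\kappa_{N+1}^2$.
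\end{proof}

\section{Main results}\label{main}

Recall that $\gamma>0$ and $p_0>2$ are the absolute constants in (\ref{scales}), and that resolution into solitons is defined by (\ref{res}).

\begin{theorem}\label{positive}
Let $q\in\W^{p_0}$ and let $u$ be the solution to (\ref{KdV}).
\begin{enumerate}
\item (Decay) If
\begin{equation}
\lim_{X\to\infty}\int_{X<|x|<2X}(q^2+q'^2)\,dx=0,\label{dyadic}
\end{equation}
then $u$ resolves into solitons along $[0,\infty)$. This applies to every smooth $q$ with bounded derivatives such that $q,q'=o(|x|^{-1/2})$.

\item (Most times) With no further assumption, $u$ resolves into solitons along the complement of a set $\mathcal{B}$ with $|\mathcal{B}\cap[0,t]|=O(t^{1-\gamma})$.

\item (Random data) Let $\alpha>1/p_0$, let $f\in C_c^\infty(0,1)$ be real, and let $\xi_n\in[-1,1]$ be independent random variables with mean zero. For
\[
q(x)=\sum_{n\in\Z}\xi_n(1+|n|)^{-\alpha}f(x-n),
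\]
almost surely $u$ resolves into solitons along $[0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorems \ref{approx} and \ref{criterion}, it suffices to show that the sum in (\ref{key}) tends to zero uniformly in $x$ along the stated set of times.

(1) Let $\mu$ be the finite measure $E^{-1/2}(1+E)^{-1}dE$ on $(0,\infty)$. By (\ref{Planch}) and the Cauchy-Schwarz inequality,
\[
r(y,E)\le C\|q_y\|_{H^1}\,\mu(I_E)^{1/2}.
\]
Fix $\varepsilon>0$ and put $E_*=-x/(12t)$, so that $x+12Et=12t(E-E_*)$. The terms with $|E-E_*|\le\varepsilon$ contribute at most $C\varepsilon$. Group the others by $\rho<|E-E_*|\le2\rho$, where $\rho=2^j\varepsilon$, $j\ge0$. For large $t$, the supports of the $q_{y(E)}$ in one group have bounded overlap and lie in $10t\rho\le|s|\le26t\rho$. So by (\ref{dyadic}) the group contributes $o(1)\mu_\rho^{1/2}$, uniformly in $x$ and $\rho$, where
\[
\mu_\rho=\mu\{E:\rho/2\le|E-E_*|\le3\rho\}.
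\]
We always have $\mu_\rho\le C\min(\sqrt\rho,1)$. Unless $\rho/4\le|E_*|\le4\rho$, this set lies in $|E|\ge\rho/4$, and then also $\mu_\rho\le C\rho^{-1/2}$. Hence $\sum_\rho\mu_\rho^{1/2}\le C$ uniformly in $E_*$. The sum in (\ref{key}) is thus at most $C\varepsilon+o(1)$, and $\varepsilon$ is arbitrary.

If $q$ has bounded derivatives and $q=O(|x|^{-1/2})$, interpolation gives $q^{(j)}=O(|x|^{-\alpha})$ for all $j$ and all $\alpha<1/2$. So $q\in\W^{p_0}$, which justifies the last sentence of (1).

(2) Call a cell \emph{heavy} if its weight is at least $hK^{-18}$. Let $n(x,t)$ be the number of heavy cells among the $(y(E),E)$. By (\ref{key}),
\begin{equation}
D(x,t)\le Ch\,n(x,t)+C/K.\label{count}
\end{equation}
We first count all heavy cells. For such a cell, $\int_{I_E}|R_y(\sqrt\lambda)|^2\sqrt\lambda\,d\lambda\ge hK^{-37}$. If there are $n_y$ of them with a given $y$, then by (\ref{Planch}) and (\ref{split})
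\[
n_yhK^{-37}\le C\|q_y\|_2^2\le C\int_{|s-y|\le2d}w_0^2\,ds+Ch/T.
\]
When $n_y\ge1$ the last term can be absorbed on the left. Summing over $y$, we see that the total number of heavy cells is $\mathcal{N}\le CK^{39}/h$.

Put $n_0=1/(Kh)$, and call $t\in[T,2T)$ \emph{bad} if $n(x,t)\ge n_0$ for some $x$. For such $(x,t)$, order the heavy cells $(y(E),E)$ by energy, and pair each cell of the lowest third with each cell of the highest third. This gives at least $n_0^2/10$ pairs of heavy cells $(y,E)$, $(y',E')$ with
\[
|E-E'|\ge\frac1{4K},\qquad|y-y'-12t(E-E')|\le hT.
\]
A given pair satisfies these inequalities only for $t$ in an interval of length at most $KhT$. By Chebyshev's inequality the bad times lie in a set of measure at most
\[
10\,\mathcal{N}^2KhT/n_0^2\le CK^{81}hT\le T/K.
\]
Let $\mathcal{B}$ be the union of these sets over all large dyadic $T$. Outside $\mathcal{B}$, (\ref{count}) gives $D\le C/K$.

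(3) For $\alpha>1/2$ part (1) applies, so let $\alpha\le1/2$. Then $T^{1-2\alpha}\le K$. We show that almost surely, for large $T$, there is no heavy cell with $|y|\ge T/K^2$. This is enough, since then $n(x,t)\le C/(hK^2)$ for all $x$, and (\ref{count}) applies.

Let $|y|\ge T/K^2$ and $k^2\ge1/(2K)$, and put $\sigma=|y|^{-\alpha}/k$. Then
\begin{equation}
d\sigma^2\le CK^{-96}\big(K^2|y|/T\big)^{-2\alpha}.\label{var}
\end{equation}
Write the equation $\LL_{q_y}\psi=k^2\psi$ in the variables given by $\psi=Ae^{ikx}+Be^{-ikx}$, $\psi'=ik(Ae^{ikx}-Be^{-ikx})$:
\[
\begin{pmatrix}A\\B\end{pmatrix}'=\frac{q_y}{2ik}\begin{pmatrix}1&e^{-2ikx}\\-e^{2ikx}&-1\end{pmatrix}\begin{pmatrix}A\\B\end{pmatrix}.
\]
The transfer matrices $I+Z_n$ across the intervals $[n,n+1]$ are independent, and at most $5d$ of the $Z_n$ are nonzero. Moreover $\|Z_n\|\le C\sigma$, and $\|\mathbb{E}Z_n\|\le C\sigma^2$ because $\mathbb{E}\xi_n=0$. The partial products satisfy
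\[
X_m-I=\sum_{n\le m}(Z_n-\mathbb{E}Z_n)X_{n-1}+\sum_{n\le m}(\mathbb{E}Z_n)X_{n-1},
\]
and the first sum is a martingale. The Burkholder and Minkowski inequalities give, in the norm of $L^8(\mathbb{P})$,
\[
\|X_m-I\|\le C\big(\sqrt d\,\sigma+d\sigma^2\big)\max_{n<m}\|X_n\|.
\]
As $d\sigma^2$ is small, $\|X_m-I\|\le C\sqrt d\,\sigma$ for all $m$. The off-diagonal entries of the full product have modulus $|R_y|/\sqrt{1-|R_y|^2}$. Hence $r(y,E)$ has norm at most $Ch\sqrt d\,\sigma$ in $L^8(\mathbb{P})$. By (\ref{var}), the cell $(y,E)$ is heavy with probability at most
\[
C(K^{36}d\sigma^2)^4\le CK^{-240}\big(K^2|y|/T\big)^{-8\alpha}.
\]
The sum over all cells with $|y|\ge T/K^2$ is at most $CK^{-240+117+98}=CK^{-25}$. This is summable over dyadic $T$, and the Borel-Cantelli lemma completes the proof.
\end{proof}

If $\LL_q\ge0$, resolution into solitons means that $\|u(\cdot,t)\|_\infty\to0$. The next theorem therefore shows that the rate in Theorem \ref{positive}(1) is sharp.

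\begin{theorem}\label{negative}
In each of the following statements $q$ is smooth and $\LL_q\ge0$.
\begin{enumerate}
\item (Failure at the threshold) For every $\varepsilon>0$ there is $q$, with
\[
|q|+|q'|\le\varepsilon(1+|x|)^{-1/2}\quad\text{and}\quad q^{(j)}=O(|x|^{-1/2})\text{ for all }j,
\]
such that $u(\cdot,t_n)$ converges locally uniformly to a nonzero function along some sequence $t_n\to\infty$.

\item (A universal solution) Let $\omega(x)\to\infty$ as $x\to+\infty$. There is $q$, vanishing for $x\le0$ and with $q^{(j)}=O(\omega(x)x^{-1/2})$ for all $j$, such that the locally uniform limit points of $u(\cdot,t)$ as $t\to\infty$ are exactly the continuous functions $P$ with $\LL_P\ge0$.

\item (Failure at all times) For every $p>4$ there are $q\in\W^p$ and a smooth solution $u$ of (\ref{KdV}), bounded in $\W^p$ on bounded time intervals, such that $\inf_{t\ge0}\|u(\cdot,t)\|_\infty>0$.
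\end{enumerate}
\end{theorem}

\begin{proof}
We first show that a small distant perturbation steers a solution to any prescribed $P\in\M_0$. Let $\nu(x,t)$ be the mKdV solution with $\nu_x+\nu^2=P$ at $t=0$. Let $a,b$ and $R_P=b/a$ be its scattering coefficients at $t=0$, and let $g_t$ be as in Lemma \ref{back}. Fix a real $\nu_0\in C_c^\infty$ with reflection coefficient $R_0$, and put
\[
V_t=(\nu_0+g_t)'+(\nu_0+g_t)^2.
\]
Denote by $U_t$ the value at time $t$ of the KdV solution with data $V_t$. We claim that
\begin{equation}
U_t\to P\quad\text{locally uniformly as }t\to\infty.\label{steer}
\end{equation}

The functions $g_t$ and $\nu(\cdot,-t)$ coincide on $[12k_1^2t,12k_2^2t]$, and outside it their $L^1$ norms tend to zero. Factoring the transfer matrices of (\ref{ZS}) accordingly, we get
\[
\mathbb{M}_{g_t}=\begin{pmatrix}\bar a&be^{-8ik^3t}\\ \bar be^{8ik^3t}&a\end{pmatrix}+o(1)
\]
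uniformly in $k\in\R$. For large $t$ the support of $g_t$ is to the right of that of $\nu_0$, so $\mathbb{M}_{\nu_0+g_t}=\mathbb{M}_{g_t}\mathbb{M}_{\nu_0}$. This matrix is uniformly bounded. Hence the reflection coefficient $R_t$ of $U_t$ has modulus bounded away from $1$, and uniformly in $k$
\[
R_t=\frac{b+\bar aR_0e^{8ik^3t}}{a+\bar bR_0e^{8ik^3t}}+o(1)=R_P+\sum_{n\ge1}c_ne^{8ink^3t}+o(1),
\]
where $c_n=a^{-2}R_0^n(-\bar b/a)^{n-1}$. Note that $|c_n|\le|R_0|\,\|R_P\|_\infty^{n-1}$.

The $V_t$ are bounded in $H^1$, and by the conservation laws so are the $U_t$. By (\ref{Planch}) the $o(1)$ term is bounded in $L^2(k^2dk)$, and so it tends to zero in $L^2$. Next, for $c\in L^2$ and any $s_0$, the inverse Fourier transform of $ce^{8ink^3t}$ tends to zero in $L^2(s_0,\infty)$. Indeed, for $c\in C_c^\infty(\R\setminus\{0\})$ this follows by integration by parts, and such $c$ are dense. Since $\sum\|c_n\|_2<\infty$, Lemma \ref{cont}(1) gives (\ref{steer}).

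Now let $P_1,P_2,\dots$ be any sequence in $\M_0$. Starting from $\nu_0=0$, put
\[
\nu_n=\nu_{n-1}+g_{t_n},\qquad q_n=\nu_n'+\nu_n^2,
\]
where $g_{t_n}$ is built from $P_n$, and let $u_n$ be the solution with data $q_n$. Once $t_n$ is chosen, Lemma \ref{exist} provides $\delta_n>0$ with the following property: changing $q_n$ by an element of $\W^4$ of $W^{8,4}$ norm at most $\delta_n$ changes $u_n(\cdot,t_n)$ by at most $1/n$. Choose $t_n\ge n$ successively, so large that
\begin{itemize}
\item[(a)] the support of $g_{t_n}$ lies to the right of $n$ and of the support of $\nu_{n-1}$;
\item[(b)] $|u_n(\cdot,t_n)-P_n|\le1/n$ on $[-n,n]$;
\item[(c)] $\|q_n-q_{n-1}\|_{W^{8,4}}\le2^{-n}\delta_m$ for all $m<n$.
\end{itemize}
Condition (b) can be met by (\ref{steer}). Condition (c) can be met because $q_n-q_{n-1}=g_{t_n}'+g_{t_n}^2$ has norm $O(t_n^{-1/4})$ by (\ref{gt}). Let $q=\lim q_n$. Then $q=0$ for $x\le0$ and $\LL_q\ge0$. In both cases below $q\in\W^p$ for all $p>2$, and so
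\begin{equation}
|u(\cdot,t_n)-P_n|\le2/n\quad\text{on }[-n,n].\label{visit}
\end{equation}

(1) Fix $k_1,k_2,\chi$, and take all $P_n$ equal to one $P\neq0$ with $\|R_P\|_\infty$ small. On the support of $g_t$ the quantities $x$ and $t$ are comparable. So (\ref{gt}) gives the stated bounds for $q$ if the $t_n$ are large enough, and (\ref{visit}) gives $u(\cdot,t_n)\to P$.

(2) We may assume that $\omega(x)\le\log x$ for large $x$. By Lemma \ref{cont}(2), choose $P_n\in\M_0$ so that every continuous $P$ with $\LL_P\ge0$ is a limit point of the sequence. By (\ref{gt}), and since $\omega\to\infty$, we can add the requirement that $|(q_n-q_{n-1})^{(j)}|\le\omega(x)x^{-1/2}$ on the support of $g_{t_n}$ for $j\le n$. This gives the decay of $q$. By (\ref{visit}) every such $P$ is a limit point of $u(\cdot,t)$. There are no others, because $\LL_{u(\cdot,t)}\ge0$ for all $t$.

(3) Take $\nu(x,t)$ as above for a nonzero $P\in\M_0$, and put $U=\nu_x+\nu^2$. By Lemma \ref{back},
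\begin{equation}
\|\partial_x^jU(\cdot,-s)\|_p^p=O(s^{1-p/2}),\qquad s\to\infty.\label{Lp}
\end{equation}
Choose $c,\rho>0$ such that $\max_{|x|\le\rho}|U(x,s)|\ge3c$ for all $s\in[-1,0]$. This time let $\nu_0=0$, and let $\nu_n(x,t)$ be the mKdV solution with data $\nu_{n-1}(\cdot,0)+\nu(\cdot-x_n,-n)$. Put
\[
u_n=\partial_x\nu_n+\nu_n^2,\qquad U^n(x,t)=U(x-x_n,t-n).
\]
As $x_n\to\infty$, the sum $\nu_{n-1}+\nu(\cdot-x_n,\cdot-n)$ solves mKdV on $0\le t\le n$ up to an error that tends to zero in $L^2$. All Sobolev norms stay bounded. So the $L^2$ energy estimate and interpolation give $u_n-u_{n-1}-U^n\to0$ in every $H^j$, uniformly on $[0,n]$. Starting from $x_0=0$, we can thus choose $x_n>x_{n-1}+1$ so large that, for $0\le t\le n$ and $j\le n$,
\begin{gather*}
|u_n-U^n|\le c\quad\text{for }|x-x_n|\le\rho,\\
|\partial_x^j(u_n-u_{n-1})|\le2^{-n}c\quad\text{for }x\le x_{n-1}+\rho,\\
\|\partial_x^ju_n\|_p^p\le\|\partial_x^ju_{n-1}\|_p^p+\|\partial_x^jU^n\|_p^p+2^{-n}.
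\end{gather*}
By the second line, the $u_n$ converge locally with all derivatives to a solution $u$ with $\LL_{u(\cdot,t)}\ge0$. By the third line, (\ref{Lp}) and $p>4$, it is bounded in $\W^p$ on bounded time intervals. For $n-1\le t\le n$ the first two lines give $|u-U^n|\le2c$ on $|x-x_n|\le\rho$. Hence $\|u(\cdot,t)\|_\infty\ge c$.
\end{proof}

The solution in part (3) is the only one with its initial data that is bounded on bounded time intervals \cite{CKV}. Parts (2) of the two theorems apply to the same solution. The universal solution tends to zero uniformly along a set of times of density one. Yet it is unbounded, since every positive constant is among its limit points, and it keeps returning close to its own initial profile on compact sets.

We end with the question about positons raised in \cite{Mat} and \cite{Ryb19}. A positon carries a singular peak to the left forever. In (\ref{res}) every soliton moves to the right, so resolution along $\mathcal{T}$ implies
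\[
\sup_{x\le0}|u(x,t)|\to0,\qquad t\to\infty,\ t\in\mathcal{T}.
\]
By Theorem \ref{positive}(2), no solution with data in $\W^{p_0}$ carries a persistent hump to the left. For Matveev's data $cx^{-1}\sin2x$, with any $c$, the limit holds over all times. The same is true almost surely for the random data of Theorem \ref{positive}(3). For $\alpha<1/2$ these include models in which the absolutely continuous spectrum is empty and the half-line operators have dense positive eigenvalues for almost every boundary condition \cite{KLS}. In all these cases the positive bound states have no effect on the solution at leading order as $t\to\infty$.

It remains open whether Theorem \ref{positive}(2) extends, with an exceptional set of density zero, to all $p\le4$.

\end{document}
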